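# Optimal Estimation of Volatility Roughness from Noisy High-frequency Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how accurately the Hurst index $H$ of a rough volatility can be estimated from $n$ prices contaminated by microstructure noise. For exactly observed prices the minimax rate is known to be $n^{-1/(4H+2)}$. We prove that with noise it is $n^{-1/(8H+4)}$, for every $H\in(0,1)$. More generally, noise of size $\tau_n$ and memory $L_n$ leads to the rate $(\tau_n^2L_n/n)^{1/(8H+4)}$. The upper bound allows an unknown smooth link between the volatility and the fractional Brownian motion, leverage, and nonstationary mixing noise whose variance depends on the volatility. It is attained, with no logarithmic loss and without knowledge of $H$, by an explicit estimator built from two layers of separated local differences. The lower bound holds already in the lognormal model with known Gaussian noise. We also treat vanishing noise, and show that trimming makes the estimator robust to price jumps.

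## 1 Introduction

Rough volatility models drive the volatility of an asset by a fractional Brownian motion with a small Hurst index $H$. They have been widely used since Gatheral et al. (2018) reported values of $H$ near $0.1$. Volatility is latent, so $H$ has to be inferred from prices, and errors in a volatility proxy can themselves look like roughness; see Fukasawa et al. (2022), Bolko et al. (2023) and Cont and Das (2024).

The optimal rate is known when $n$ prices on a fixed interval are observed exactly. Gloter and Hoffmann (2007) and Szymanski (2024) obtained the rate $n^{-1/(4H+2)}$ for a fractional Brownian motion in additive noise. Rosenbaum (2008) established it for stochastic volatility with $H>1/2$. Chong et al. (2024a) proved that it is minimax in the rough lognormal model, and Chong et al. (2024b) derived a central limit theorem in a semiparametric model.

At the highest frequencies, however, prices carry microstructure noise. For noisy prices, the optimal rate for integrated volatility is $n^{-1/4}$ (Gloter and Jacod, 2001; Reiß, 2011), and the volatility of a semimartingale volatility can be estimated at the rate $n^{-1/8}$ (Li et al., 2022). Chong and Todorov (2025) give a consistent test for roughness. To our knowledge, the minimax rate for $H$ under noise has remained open, even for independent Gaussian noise.

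There are three obstacles. First, the noise is serially dependent and its variance changes over time, possibly more roughly than the volatility does. Second, the nonlinear link between the fractional Brownian motion and the volatility causes a bias that exceeds the stochastic error when $H<1/4$. Third, under leverage the error of a volatility proxy is correlated with later changes in the volatility.

Our starting point is an idea of Chang et al. (2018), who estimate the covariance matrix of the noise. They difference the data at a lag that is long compared with the memory of the noise and short compared with the time scale of the signal. They also measure that memory by a parameter $L_n$ that may diverge. We use this separation twice. It first produces local variance proxies that are insensitive to the law of the noise. We then regard the volatility as the latent signal and the proxy errors as its noise, and difference again.

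We prove that the minimax rate is $(\tau_n^2L_n/n)^{1/(8H+4)}$, where $\tau_n$ is the size of the noise. The upper bound holds in a semiparametric model, and the lower bound in a two-parameter submodel. Thus an unknown link, leverage and an unknown noise law cost nothing in rate.

Several other ingredients have precedents. Local averaging follows Jacod et al. (2009), and products of differences with disjoint end points appear in Li and Linton (2022). Iterated bias correction for $H$ is due to Chong et al. (2024a,b), and biases of this type were found by Nourdin et al. (2010). Conditioning on the distant past is the device behind stochastic sewing (Lê, 2020; Matsuda and Perkowski, 2024). Matching two hypotheses at a critical scale follows Gloter and Hoffmann (2007). Munk and Schmidt-Hieber (2010) give related Gaussian bounds for noisy prices.

Section 2 introduces the model and the estimator, and Section 3 gives the upper and lower bounds. Sections 4 and 5 deal with small noise and jumps. Section 6 discusses what remains open, and Section 7 contains the proofs.

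## 2 Methodology

### 2.1 Model and data

We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable and $\mathrm i$ for the imaginary unit. The relation $a\lesssim b$ means $a\le Cb$ for large $n$, with $C$ uniform over the model class, and $a\asymp b$ means $a\lesssim b\lesssim a$. The symbol $O_p$ is also uniform over the class.

Let $B$ be a two-sided Brownian motion and $B^\perp$ an independent Brownian motion, both relative to a filtration $(\mathcal F_t)$. For $t\ge0$ let $W_t=\rho B_t+(1-\rho^2)^{1/2}B_t^\perp$, with $\rho\in[-1,1]$. The efficient log-price on $[0,1]$ satisfies
$$
dX_t=\mu_t\,dt+\sigma_t\,dW_t,\qquad \sigma_t=f(t,G_t),\qquad G_t=\int_{-\infty}^t\{K(t-v)-K(-v)\}\,dB_v. \tag{1}
$$
Here $X_0$ is arbitrary, $\mu$ is progressively measurable, and $K(u)=c_Hu^{H-1/2}1\{u>0\}$. The constant $c_H$ makes $G$ a standard fractional Brownian motion. We fix $0<H_-<H_+<1$, a number $\varphi>0$ and an increasing function $\Gamma$ with $\Gamma(r)\ge e^r$.

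**Assumption 1.** $H\in[H_-,H_+]$ and $f\in C^\infty(\mathbb R^2)$. For each integer $r\ge1$, the derivatives of $f$ of order at most $r$ are bounded by $\Gamma(r)$ on $[-r,r]^2$. Moreover, $|\partial_x(f^2)(0,0)|\ge1/\Gamma(1)$ and $\sup_t\|\mu_t\|_{16}\le\Gamma(1)$.

This covers lognormal, affine and polynomial links with smooth intraday seasonality. The lower bound on $\partial_x(f^2)$ ensures that the volatility responds to $G$. All of $f$, $\rho$, $\mu$ and $H$ are unknown. We observe
$$
Y(i/n)=X_{i/n}+U_i,\qquad i=0,\dots,n.
$$
Put $\mathcal G=\mathcal F_1$. Let $\alpha_n(m)$ be the $\alpha$-mixing coefficients of $(U_i)$ under its conditional law given $\mathcal G$.

**Assumption 2.** Almost surely, for all $i$ and all $m\ge1$,
$$
\mathbb E(U_i\mid\mathcal G)=0,\qquad \mathbb E(U_i^{20}\mid\mathcal G)\le\tau_n^{20},\qquad \alpha_n(m)\le\Gamma(1)\exp\{-(m/L_n)^\varphi\}.
$$

The mixing condition is a conditional version of Assumption 1 of Chang et al. (2018). No stationarity is required. The conditional variance of the noise may depend on the whole volatility path and need not be continuous in time.

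**Assumption 3.** $0<\tau_n\le1\le L_n$ and $\tau_n(n/L_n)^{1/2}(\log n)^{-1/\varphi}\to\infty$.

This holds for fixed $\tau_n$ and $L_n$. We denote by $\mathcal P$ the class of models satisfying Assumptions 1 and 2, and set
$$
k=\lceil\tau_n(nL_n)^{1/2}\rceil,\qquad N=n/k\asymp\tau_n^{-1}(n/L_n)^{1/2},\qquad v_n(H)=N^{-1/(4H+2)}. \tag{2}
$$
Under Assumption 3, $N\to\infty$. It plays the role of an effective sample size.

### 2.2 Estimation of $H$

Let $R=\lceil1/(4H_-)\rceil$. For an integer $M\ge1$ and levels $j=0,\dots,R$, define
$$
d_j=2^{R-j}/n,\qquad \delta_j=48Mkd_j,\qquad \delta=\delta_0,\qquad J=\lfloor1/\delta\rfloor,\qquad t_b=b\delta .
$$
At level $j$, block $b\in\{0,\dots,J-1\}$ is the interval $[t_b,t_b+\delta_j]$. We divide it into $6M$ cells of length $8kd_j$. In cell $l\in\{0,\dots,6M-1\}$ we average the data over four segments,
$$
\bar Y_r=\frac1k\sum_{p=0}^{k-1}Y\big(t_b+\{8kl+2k(r-1)+p\}d_j\big),\qquad r=1,\dots,4,
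$$
and form
$$
\zeta_{j,b,l}=\frac{(\bar Y_4-\bar Y_1)(\bar Y_3-\bar Y_2)}{2kd_j}.
$$
At a given level, distinct segments are more than $k$ observations apart, so their noise averages are almost independent. The two price differences overlap in time. Hence $\zeta_{j,b,l}$ is a nearly unbiased proxy for a local average of $\sigma_t^2$, and no noise parameter has to be estimated.

Let $w_l=-2$ for $2M\le l<4M$, and $w_l=1$ otherwise. We take second differences of the proxies, separately over even and odd cells:
$$
T^{(\iota)}_{j,b}=\frac1M\sum_{l\equiv\iota\ (\mathrm{mod}\,2)}w_l\,\zeta_{j,b,l}\quad(\iota=0,1),\qquad
\Pi_{j,b}=T^{(0)}_{j,b}T^{(1)}_{j,b},\qquad Q_j=\frac1J\sum_{b=0}^{J-1}\Pi_{j,b}.
$$
The two factors measure the same change in volatility from disjoint cells. The levels are exact dilations of one another and share the starting points $t_b$. We will show that, with $z=2^{-2H}$,
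$$
Q_j=\sum_{r=1}^R\Theta_r\,\delta^{2rH}z^{rj}+O_p(\delta^{2H+1/2}), \tag{3}
$$
where the random coefficients $\Theta_r$ do not depend on $j$. The terms with $r\ge2$ are the bias caused by the link. They can be removed without computing them.

Let $[\,\cdot\,]$ denote projection onto $[2^{-2H_+},2^{-2H_-}]$, and read a ratio with zero denominator as zero. Write
$$
\pi_x(y)=\prod_{r=2}^R(y-x^r)=\sum_{j=0}^{R-1}\pi_{x,j}\,y^j ,
$$
and define
$$
z_0=\Big[\frac{Q_1}{Q_0}\Big],\qquad z_{p+1}=\Bigg[\frac{\sum_j\pi_{z_p,j}Q_{j+1}}{\sum_j\pi_{z_p,j}Q_j}\Bigg],\qquad \hat H(M)=-\tfrac12\log_2z_R .
$$
The best $M$ depends on $H$, so we use the pilot $\tilde H=\hat H(\lceil N^{2/3}\rceil)$. Let $\hat M$ be the smallest power of two not below $N^{2\tilde H/(2\tilde H+1)}$. Our estimator is $\hat H=\hat H(\hat M)$.

## 3 Theoretical analysis

**Theorem 1.** *Under Assumption 3,*
$$
\lim_{D\to\infty}\ \limsup_{n\to\infty}\ \sup_{\mathcal P}\ \mathbb P\{|\hat H-H|>Dv_n(H)\}=0 .
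$$

**Remark 1.** For fixed $\tau_n$ and $L_n$ the rate is $n^{-1/(8H+4)}$. The proof applies equally to any $k$ of the order given in (2). In this case we may therefore take $k=\lceil n^{1/2}\rceil$, which uses no information about the noise.

Let $\mathcal P_0\subset\mathcal P$ consist of the models with $\mu=0$, $\rho=0$ and $\sigma_t^2=\exp(\eta G_t)$ for some $\eta\in[1/2,2]$, in which the noise is stationary, Gaussian and independent of $\mathcal G$.

**Theorem 2.** *Under Assumption 3 there is $c>0$ such that the following holds for all large $n$. Let $H$ and $H'=H+2cv_n(H)$ lie in $[H_-,H_+]$. Then $\mathcal P_0$ contains two models with indices $H$ and $H'$, and with the same noise law, under which the laws of the data are within total variation distance $1/2$. Consequently, every estimator has error at least $cv_n(H)$ with probability at least $1/4$ under one of them.*

**Remark 2.** (i) Since $v_n(H')/v_n(H)\to1$, Theorems 1 and 2 show that
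$$
v_n(H)\asymp(\tau_n^2L_n/n)^{1/(8H+4)}
$$
is the minimax rate locally at every $H\in(H_-,H_+)$.

(ii) Suppose $H_-<1/2\le H_+$, and consider testing $H=1/2$ against $H\le1/2-r_n$. If $r_nN^{1/4}\to\infty$, the test that rejects when $\hat H<1/2-r_n/2$ has vanishing error probabilities. By Theorem 2 with $H'=1/2$, no test achieves this when $r_nN^{1/4}$ is a small enough constant. For fixed noise, the separation rate for detecting roughness is thus $n^{-1/8}$.

In short, the noise affects the rate only by replacing $n$ with $N$.

## 4 The effect of small noise

Assumption 3 excludes noise that is comparable to a single return or smaller. This restriction can be dropped when the memory is bounded.

**Theorem 3.** *Replace Assumption 3 by the conditions that $0\le\tau_n\le1$ and that $\alpha_n(m)=0$ for $m>L$, where $L$ is a fixed positive integer. Take $k=\max\{L,\lceil\tau_nn^{1/2}\rceil\}$ and $N=n/k$. Then Theorems 1 and 2 remain valid, and*
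$$
v_n(H)\asymp\{\min(n,\ n^{1/2}/\tau_n)\}^{-1/(4H+2)} .
$$

The noise is therefore harmless exactly when $\tau_n\lesssim n^{-1/2}$. At $\tau_n=0$ we recover the known rate of Chong et al. (2024a).

## 5 Robustness against jumps

Suppose now that we observe $X_{i/n}+S_{i/n}+U_i$, where $S$ is piecewise constant. The times and sizes of its jumps may depend on $X$ and $U$ in any way. Let $\hat H^{\rm tr}$ be defined like $\hat H$, except that each sum $Q_j$ omits the $\lfloor J^{1/3}\rfloor$ terms $\Pi_{j,b}$ of largest modulus. We keep the normalization $1/J$.

**Theorem 4.** *Suppose that, with probability tending to one uniformly, $S$ has at most $N^{1/10}$ jumps. Then $\hat H^{\rm tr}$ satisfies the conclusion of Theorem 1, in the setting of either Theorem 1 or Theorem 3.*

This includes jumps of finite activity and isolated recording errors.

## 6 Discussion

We have determined the minimax rate for the Hurst index of a latent volatility observed through noisy prices, together with its dependence on the size and memory of the noise.

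Our results concern rates only. We give no central limit theorem, efficiency bound or numerical study. The estimator discards data in order to make its levels exact dilations, so its constants are unlikely to be good. When $\tau_n^2L_n$ varies with $n$, the choice of $k$ uses its order. Jumps of infinite activity, irregular sampling, and noise whose conditional mean depends on the returns are not covered.

## 7 Proofs

### 7.1 Proof of Theorem 1

By Dudley's bound and self-similarity,
$$
\mathbb E\sup_{t\le t_0}|G_t|\lesssim t_0^{H_-},\qquad 0<t_0\le1. \tag{4}
$$
Multiplying $f$ by a smooth cutoff equal to one on $[-r,r]^2$ does not change $X$ on the event $\{\sup_{t\le1}|G_t|\le r\}$. The probability of this event tends to one uniformly as $r\to\infty$. Our upper bounds are statements in probability, so in proving them we may assume that $f$ is supported in a fixed square. Then
$$
f(t,x)=\int e^{\mathrm i(\omega t+\lambda x)}\,\nu(d\omega,d\lambda),\qquad \int(1+|\omega|+|\lambda|)^p\,d|\nu|\lesssim1\quad\text{for every fixed }p. \tag{5}
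$$

Call $M$ *admissible* if $e^{-2}N^{2H/(2H+1)}\le M\le2N^{2/3}$. For such $M$,
$$
\delta_j\asymp\delta\asymp J^{-1}\asymp M/N\lesssim N^{-1/3},\qquad M^{-1/2}\lesssim\delta^H. \tag{6}
$$
A superscript $\circ$ marks statistics computed from $X_t^\circ=\int_0^t\sigma_s\,dW_s$ in place of $Y$. Let $a$ equal $3$, $-6$ and $3$ on the three thirds of $[0,1]$, and put $\kappa(H)=\mathrm{Var}(\int_0^1a(u)G_u\,du)$. This is a positive continuous function of $H$.

We need two propositions, proved in Sections 7.2 and 7.3.

**Proposition 1.** *For admissible $M$, we have $\|T^{\circ(\iota)}_{j,b}\|_8\lesssim\delta^H$. There are real random variables $\Theta_1,\dots,\Theta_R$, not depending on $j$, such that $|\Theta_r|\lesssim1$,*
$$
\Big\|Q_j^\circ-\sum_{r=1}^R\Theta_r\delta^{2rH}z^{rj}\Big\|_2\lesssim\delta^{2H+1/2},
$$
*and*
$$
\Big|\Theta_1-\frac{\kappa(H)}J\sum_b\{\partial_x(f^2)(t_b,G_{t_b})\}^2\Big|\lesssim M^{-H}+M^{-1/2}.
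$$

**Proposition 2.** *For admissible $M$, we have $\|Q_j-Q_j^\circ\|_2\lesssim\delta^{2H+1/2}$ and $\|\Pi_{j,b}\|_4\lesssim\delta^{2H}$.*

Together they give (3). By Assumption 1, $|\partial_x(f^2)|\gtrsim1$ on a fixed neighbourhood of the origin. By (4), the path $(t,G_t)_{t\le t_0}$ stays in that neighbourhood with probability tending to one as $t_0\to0$. On this event $\Theta_1\gtrsim t_0$ for large $n$.

Hence, on an event of probability arbitrarily close to one,
$$
\frac{Q_j}{\Theta_1\delta^{2H}}=z^j+\sum_{r=2}^R\vartheta_rz^{rj}+O(\delta^{1/2}),\qquad |\vartheta_r|\lesssim\delta^{2H},
$$
with constants depending on that probability. In particular, $|z_0-z|\lesssim\delta^{2H}+\delta^{1/2}$.

For $2\le r\le R$ we have $|\pi_x(z^r)|\lesssim|x-z|$. Therefore, for $i=0,1$,
$$
\frac{\sum_j\pi_{x,j}Q_{j+i}}{\Theta_1\delta^{2H}}=z^i\pi_x(z)+O(\delta^{2H}|x-z|+\delta^{1/2}).
$$
Since $z-z^r\ge z-z^2\gtrsim1$, we have $\pi_x(z)\gtrsim1$ for $x$ near $z$. It follows that
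$$
|z_{p+1}-z|\lesssim\delta^{2H}|z_p-z|+\delta^{1/2}.
$$
Because $2RH\ge1/2$, we obtain $|z_R-z|\lesssim\delta^{1/2}$. Thus, for every admissible $M$,
$$
\hat H(M)-H=O_p\{(M/N)^{1/2}\}. \tag{7}
$$

The pilot value of $M$ is admissible, so $|\tilde H-H|\le1/\log N$ with probability tending to one. On this event $\hat M$ is a power of two between $e^{-2}N^{2H/(2H+1)}$ and $2e^2N^{2H/(2H+1)}$, and it is admissible. There are boundedly many such values, and each satisfies $(M/N)^{1/2}\asymp v_n(H)$. A union bound in (7) finishes the proof. $\square$

### 7.2 Proof of Proposition 1

Fix $j$ and put $\varepsilon=\delta_j^H\asymp\delta^H$. For block $b$ let
$$
\tilde W_u=\delta_j^{-1/2}(W_{t_b+\delta_ju}-W_{t_b}),\qquad \tilde G_u=\varepsilon^{-1}(G_{t_b+\delta_ju}-G_{t_b}),
$$
and define $\tilde B$ in the same way as $\tilde W$. On $[0,1]$, the pair $(\tilde G,\tilde W)$ has the law of $(G,W)$, whatever $j$ and $b$ are.

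In rescaled time, the two price differences in cell $l$ are stochastic integrals of step functions $g_{1,l}$ and $g_{2,l}$. These take values in $[0,1]$, are supported in $[l/(6M),(l+1)/(6M)]$, and do not depend on $j$ or $b$. By construction,
$$
g_{1,l}\,g_{2,l}=g_{2,l},\qquad \int g_{2,l}=\frac1{24M}.
$$
For adapted complex processes $\phi,\phi'$ on $[0,1]$, define
$$
\mathcal T_\iota(\phi,\phi')=24\sum_{l\equiv\iota}w_l\int g_{1,l}\,\phi\,d\tilde W\int g_{2,l}\,\phi'\,d\tilde W
=\int_0^1a_\iota\phi\phi'\,du+\mathcal R_\iota(\phi,\phi'), \tag{8}
$$
where $a_\iota=24\sum_{l\equiv\iota}w_lg_{2,l}$. Then $T^{\circ(\iota)}_{j,b}=\mathcal T_\iota(\sigma_{t_b+\delta_j\cdot},\sigma_{t_b+\delta_j\cdot})$.

The function $a_\iota$ is bounded. It is a second difference of translates of one function, so it is orthogonal to affine functions.

Write $|\!|\!|\phi|\!|\!|_p=\sup_u\|\phi_u\|_p$. The bilinear form $\mathcal R_\iota$ is a sum of $3M$ martingale differences, one for each cell. By the Burkholder–Davis–Gundy inequality, each has $L^p$ norm $\lesssim M^{-1}|\!|\!|\phi|\!|\!|_{2p}|\!|\!|\phi'|\!|\!|_{2p}$. Applying that inequality again, for fixed $p\ge2$,
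$$
\mathbb E\,\mathcal R_\iota(\phi,\phi')=0,\qquad \|\mathcal R_\iota(\phi,\phi')\|_p\lesssim M^{-1/2}|\!|\!|\phi|\!|\!|_{2p}|\!|\!|\phi'|\!|\!|_{2p}. \tag{9}
$$

For $\psi=(\psi_1,\dots,\psi_4)$ put
$$
\Phi(\psi)=\mathcal T_0(e^{\psi_1},e^{\psi_2})\,\mathcal T_1(e^{\psi_3},e^{\psi_4}).
$$
For $\xi=(\omega_q,\lambda_q)_{q\le4}$ put $|\xi|=1+\sum_q(|\omega_q|+|\lambda_q|)$, $\Omega=\sum_q\omega_q$ and $\Lambda=\sum_q\lambda_q$. By (5) and the stochastic Fubini theorem,
$$
\Pi^\circ_{j,b}=\int\Xi_b\,\Phi(\psi^b)\,\nu^{\otimes4}(d\xi), \tag{10}
$$
where
$$
\Xi_b=e^{\mathrm i\Omega t_b+\mathrm i\Lambda G_{t_b}},\qquad \psi_q^b(u)=\mathrm i\lambda_q\varepsilon\tilde G_u+\mathrm i\omega_q\delta_ju .
$$
We will centre $\Phi(\psi^b)$ at $A(\varepsilon)$, where
$$
A(x)=\mathbb E\,\Phi\Big(\big(\mathrm i\lambda_qx\tilde G_u+\tfrac12\lambda_q\Lambda x^2u^{2H}\big)_{q\le4}\Big),\qquad A_r=\frac{A^{(2r)}(0)}{(2r)!}.
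$$
The function $A$ depends on neither $j$ nor $b$. The following three lemmas are proved in Sections 7.7–7.9.

**Lemma 1.** *Let $\theta\gtrsim M^{-1/2}$. Let the $\psi_q$ be adapted, with real parts bounded above by a constant and $|\!|\!|\psi_q|\!|\!|_8\lesssim\theta$.*

*(i) Both factors of $\Phi(\psi)$ have $L^8$ norm $\lesssim\theta$.*

*(ii) Suppose also that $\sup_u|\mathbb E\psi_q(u)|\lesssim\theta^2$. Let the $y_q$ be deterministic $C^2$ functions with $y_q(0)=0$ and real parts bounded above by a constant. With $|y|_p=\sum_q\int_0^1|y_q^{(p)}|$ for $p=1,2$,*
$$
|\mathbb E\Phi(\psi+y)-\mathbb E\Phi(\psi)|\lesssim\theta^2|y|_1+(|y|_2+|y|_1^2)^2 .
$$

**Lemma 2.** *The function $A$ is smooth and even, and $A(0)=0$. For fixed $r$, we have $|A^{(r)}(x)|\lesssim|\xi|^r$ when $|x|\le1/|\xi|$. Moreover,*
$$
A_1=-(\lambda_1+\lambda_2)(\lambda_3+\lambda_4)\kappa(H)+O\{|\xi|^2(M^{-H}+M^{-1/2})\}.
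$$

**Lemma 3.** *Let $\gamma=\min(H_-,1/2)$ and $|\xi|\le\delta^{-\gamma}$, and put $D_b=\Xi_b\{\Phi(\psi^b)-A(\varepsilon)\}$. If $m\ge1$ and $s=t_b-m\delta_j\ge0$, then*
$$
\|\mathbb E(D_b\mid\mathcal F_s)\|_2\lesssim|\xi|^8\varepsilon^2(\varepsilon m^{H-1}+m^{-2}).
$$

By (6), Lemma 1(i) applies to $\psi^b$ with $\theta=|\xi|\varepsilon$. Integrating the bound for one factor against $|\nu|^{\otimes2}$ gives $\|T^{\circ(\iota)}_{j,b}\|_8\lesssim\delta^H$.

Suppose that $|\xi|\le\delta^{-\gamma}$, so that $|\xi|\varepsilon\le1$. Lemmas 1(i) and 2 give $\|D_b\|_2\lesssim|\xi|^2\varepsilon^2$. For $b'\le b-2$, the variable $D_{b'}$ is $\mathcal F_{t_{b'+1}}$-measurable. Lemma 3 with $m=2^j(b-b'-1)$ and the Cauchy–Schwarz inequality then yield
$$
\mathbb E\Big|\sum_bD_b\Big|^2\lesssim|\xi|^{10}\varepsilon^4J\Big\{1+\sum_{l=1}^J(\varepsilon l^{H-1}+l^{-2})\Big\}\lesssim|\xi|^{10}\varepsilon^4J,
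$$
because $\varepsilon J^H\le1$. By Lemma 2,
$$
A(\varepsilon)=\sum_{r=1}^RA_r\varepsilon^{2r}+O(|\xi|^{2R+2}\varepsilon^{2R+2}),
$$
and $\varepsilon^{2R}\le\delta^{1/2}$. Hence, for a fixed $p$,
$$
\Big\|\frac1J\sum_b\Xi_b\Big\{\Phi(\psi^b)-\sum_{r=1}^RA_r\varepsilon^{2r}\Big\}\Big\|_2\lesssim|\xi|^p\,\delta^{2H+1/2}. \tag{11}
$$

Now suppose that $|\xi|>\delta^{-\gamma}$. The integrands $e^{\psi_q^b}$ have modulus one, so by (8), (9) and Lemma 2 the left side of (11) is $\lesssim|\xi|^{2R}$. Since $1\le|\xi|^{3/\gamma}\delta^3$, (11) holds in this case too, after enlarging $p$.

Integrate (11) against $|\nu|^{\otimes4}$, use (10), and put
$$
\Theta_r=\mathrm{Re}\ \frac1J\sum_b\int\Xi_bA_r\,\nu^{\otimes4}(d\xi).
$$
Since $\varepsilon^{2r}=\delta^{2rH}z^{rj}$, this gives the expansion of $Q_j^\circ$, and $|\Theta_r|\lesssim1$ by (5). The formula for $\Theta_1$ follows from Lemma 2 and the identity
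$$
\partial_x(f^2)(t,x)=\int\mathrm i(\lambda_1+\lambda_2)\,e^{\mathrm i(\omega_1+\omega_2)t+\mathrm i(\lambda_1+\lambda_2)x}\,d\nu^{\otimes2}. \qquad\square
$$

### 7.3 Proof of Proposition 2

Fix $j$ and drop it from the notation. Put $\Delta=k/n\asymp kd_j$. By (6), $\Delta\lesssim\delta^{2H+1}$. A superscript $X$ marks statistics computed from $X$.

*The drift.* In each price difference, the martingale part has $L^{16}$ norm $\lesssim\Delta^{1/2}$ and the drift part has $L^{16}$ norm $\lesssim\Delta$. Hence
$$
\|T^{X(\iota)}_b-T_b^{\circ(\iota)}\|_8\lesssim\Delta^{1/2}\lesssim\delta^{H+1/2}.
$$
With Proposition 1 this gives
$$
\|T_b^{X(\iota)}\|_8\lesssim\delta^H,\qquad \|Q^X-Q^\circ\|_2\lesssim\delta^{2H+1/2}. \tag{12}
$$

*Moments of the noise averages.* We use Davydov's (1968) inequality. If $V$ and $V'$ are measurable with respect to $\sigma$-fields with mixing coefficient $\alpha$, and $1/p+1/q<1$, then
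$$
|\mathrm{Cov}(V,V')|\lesssim\alpha^{1-1/p-1/q}\|V\|_p\|V'\|_q .
$$
We apply it conditionally on $\mathcal G$, with the convention $\alpha_n(0)=1$.

Let $\bar U$ be the average of the noise over one segment. Expand $\bar U^4$, and split each ordered quadruple of indices at its largest gap $m$, counted in steps of the segment. There are $O\{k(m+1)^2\}$ quadruples with that largest gap. The product of the two expectations vanishes unless the split is into two pairs. Therefore
$$
\mathbb E(\bar U^4\mid\mathcal G)\lesssim\frac{\tau_n^4}{k^4}\Big[k\sum_m(m+1)^2\alpha_n(m)^{4/5}+\Big\{k\sum_m\alpha_n(m)^{4/5}\Big\}^2\Big]\lesssim\frac{\tau_n^4L_n^2}{k^2}\le\Delta^2. \tag{13}
$$
Here we used $k\ge L_n$ and $k^2\ge\tau_n^2nL_n$.

*Independent segments.* Let $\mathbb E^*$ refer to the law under which the segment averages keep their conditional marginals but are independent given $\mathcal G$. In a cell, let $x_1,x_2$ be the two price differences and $u_1,u_2$ the two noise differences. Then
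$$
\zeta-\zeta^X=\frac{x_1u_2+u_1x_2+u_1u_2}{2kd_j}.
$$
Under $\mathbb E^*$ and given $\mathcal G$, these variables are centred and independent across cells. By (13), their conditional fourth moments are $\lesssim\chi^4$, where $\chi=1+(|x_1|+|x_2|)\Delta^{-1/2}$ satisfies $\|\chi\|_{16}\lesssim1$.

Put $V_b^{(\iota)}=T_b^{(\iota)}-T_b^{X(\iota)}$, and let $\bar\chi_b^4$ be the average of $\chi^4$ over the cells of block $b$. Then
$$
\mathbb E^*\{(V_b^{(\iota)})^4\mid\mathcal G\}\lesssim M^{-2}\bar\chi_b^4 .
$$
The variables
$$
\Pi_b-\Pi_b^X=T_b^{X(0)}V_b^{(1)}+V_b^{(0)}T_b^{X(1)}+V_b^{(0)}V_b^{(1)}
$$
are conditionally centred and independent over $b$. By (6), (12) and Hölder's inequality,
$$
\mathbb E^*(\Pi_b-\Pi_b^X)^4\lesssim\delta^{4H}M^{-2}+M^{-4}\lesssim\delta^{8H},\qquad \mathbb E^*(Q-Q^X)^2\lesssim\delta^{4H}/J. \tag{14}
$$

*The true law.* Both quantities under $\mathbb E^*$ in (14) are polynomials of degree at most 16 in the segment averages. They have at most $n^C$ monomials, with $\mathcal G$-measurable coefficients of expected modulus at most $n^C$.

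Order the segments of a monomial in time and split them off one by one. Davydov's and Hölder's inequalities show that its conditional expectations under the two laws differ by $\lesssim\alpha_n(k)^{1/5}$. By Assumptions 2 and 3, this is smaller than any power of $1/n$. Since $\delta\ge1/n$, (14) also holds with $\mathbb E$ in place of $\mathbb E^*$. Combining it with (12) proves the proposition. $\square$

### 7.4 Proof of Theorem 2

For centred Gaussian laws with covariance matrices $\Sigma\succ0$ and $\Sigma'$,
$$
\mathrm{TV}\le2\,\|\Sigma^{-1/2}(\Sigma'-\Sigma)\Sigma^{-1/2}\|_F. \tag{15}
$$
This follows from Pinsker's inequality when the Frobenius norm is at most $1/2$, and is trivial otherwise.

*Step 1: the hypotheses.* In this proof let $\delta=v_n(H)^2$ and $\epsilon=2c\delta^{1/2}$, with $c\le1$. Implicit constants do not depend on $c$.

A centred Gaussian process $V$ with stationary increments and $V_0=0$ has spectral density $s$ if
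$$
\mathbb E(V_t-V_u)^2=\int|e^{\mathrm itx}-e^{\mathrm iux}|^2s(x)\,dx .
$$
For $\eta G$ this density is $\eta^2C_H|x|^{-1-2H}$, where $C_H$ is positive and continuous in $H$. Take the parameters $(H,1)$ and $(H',\eta')$, with $H'=H+\epsilon$ and $\eta'^2=C_H\delta^{-2\epsilon}/C_{H'}$. Then $\eta'\to1$, and the two spectral densities satisfy
$$
s_1(x)=s_0(x)(\delta|x|)^{-2\epsilon}.
$$
Let $s_*$ equal $s_1$ on $|x|\le1/\delta$ and $s_0$ elsewhere. Let $V^0,V^1,V^*$ be the corresponding continuous processes. We compare the data generated by the log-variances $V^0$ and $V^1$ through those generated by $V^*$.

*Step 2: low frequencies.* We use the classical Hilbert–Schmidt method (Ibragimov and Rozanov, 1978). Fix finitely many distinct times $t\in(0,1]$. Let $\Sigma_0$ and $\Sigma_*$ be the covariance matrices of $V^0$ and $V^*$ at these times. Put $w(x)=x^2s_0(x)$ and $r=s_*/s_0-1$.

Orthonormalize the functions $(e^{\mathrm itx}-1)/(\mathrm ix)$ in $L^2(w)$ by means of $\Sigma_0^{-1/2}$, and call the result $(F_p)$. The matrix $\Sigma_0^{-1/2}(\Sigma_*-\Sigma_0)\Sigma_0^{-1/2}$ has entries $\int F_p\bar F_{p'}rw$. By Bessel's inequality, its squared Frobenius norm is at most
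$$
\int r^2w\sum_p|F_p|^2 .
$$

Every $F$ in the span of the $F_p$ is the Fourier transform of a bounded function supported in $[0,1]$. Thus $F=F*\phi$ for one fixed Schwartz function $\phi$. If $\int|F|^2w=1$, the Cauchy–Schwarz inequality gives
$$
|F(x)|^2\le\int\frac{|\phi(x-y)|^2}{w(y)}\,dy\lesssim(1+|x|)^{2H-1}.
$$
Taking the supremum over such $F$ gives the same bound for $\sum_p|F_p(x)|^2$.

The function $r$ vanishes for $|x|>1/\delta$. Elsewhere, $|r(x)|\le2\epsilon(\delta|x|)^{-2\epsilon}\log\{1/(\delta|x|)\}$. Hence the squared Frobenius norm is
$$
\lesssim\int_{|x|\le1/\delta}r^2\Big(\frac{|x|}{1+|x|}\Big)^{1-2H}dx\lesssim\epsilon^2\log^2\delta+\epsilon^2/\delta\lesssim c^2 .
$$
The bound is uniform over the finite sets of times. By (15), the laws of $V^0$ and $V^*$ on $C[0,1]$ are within total variation distance $O(c)$. The same is then true of the data they generate.

*Step 3: high frequencies.* Construct $V^*$ and $V^1$ from the same Gaussian spectral measure. Then
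$$
\mathbb E(V_t^*-V_t^1)^2\le4\int_{|x|>1/\delta}(s_0^{1/2}-s_1^{1/2})^2\le4\epsilon^2\int_{|x|>1/\delta}s_0(x)\log^2(\delta|x|)\,dx\lesssim\epsilon^2\delta^{2H}\asymp\frac{c^2}N. \tag{16}
$$
Since $s_*\le s_0+s_1$, Dudley's bound gives a constant $C_0$ such that both paths are bounded by $C_0$ with probability at least $7/8$.

*Step 4: the noise.* Let $\ell$ range over the powers of two not exceeding $L_n$, and let the $\beta_{\ell,i}$ be independent standard normal variables. Put
$$
U_i=c_0\tau_n\sum_\ell(\ell/L_n)^{1/8}\,\ell^{-1/2}\sum_{p=0}^{\ell-1}\beta_{\ell,i-p}.
$$
Its variance is $\lesssim c_0^2\tau_n^2$, and $\alpha_n(m)=0$ for $m\ge L_n$. As mixing coefficients never exceed $1/4$, Assumption 2 holds for a small absolute constant $c_0$.

Write $\mathsf T(g)$ for the Toeplitz matrix with entries $(2\pi)^{-1}\int_{-\pi}^\pi e^{\mathrm i(i-i')\omega}g(\omega)\,d\omega$. The noise has covariance matrix $\mathsf T(g)$, where
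$$
g(\omega)=c_0^2\tau_n^2\sum_\ell(\ell/L_n)^{1/4}\frac{\sin^2(\ell\omega/2)}{\ell\sin^2(\omega/2)}\gtrsim\tau_n^2L_n^{-1/4}\min(L_n,|\omega|^{-1})^{5/4}.
$$
The inequality follows by keeping only the largest $\ell\le\pi/|\omega|$.

Put $q(\omega)=e^{-C_0}/n+|1-e^{\mathrm i\omega}|^2g(\omega)$. Splitting the integral at $|\omega|=1/L_n$ and using $\tau_n^2n\ge L_n$, we get
$$
\int_{-\pi}^\pi q^{-2}\lesssim\frac{n^2}{\tau_n(nL_n)^{1/2}}+\frac{L_n}{\tau_n^4}\lesssim nN. \tag{17}
$$

*Step 5: comparison of the returns.* Given a log-variance path $v$ bounded by $C_0$, the vector of observed returns is centred Gaussian with covariance
$$
\Sigma_v=\mathrm{diag}\Big(\int_{(i-1)/n}^{i/n}e^{v_t}dt\Big)+\mathsf T(|1-e^{\mathrm i\omega}|^2g)\succeq\mathsf T(q).
$$
We have $\mathsf T(q)^{-1}\preceq\mathsf T(1/q)$. Indeed, $x^\top\mathsf T(q)^{-1}x=\sup_y\{2x^\top y-y^\top\mathsf T(q)y\}$, and in the Fourier domain we may bound the integrand by its pointwise maximum.

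For a second such path $v'$, the matrix $E=\Sigma_{v'}-\Sigma_v$ is diagonal, and $\|E\|_F^2\lesssim n^{-1}\|v-v'\|^2_{L^2[0,1]}$. The map $A\mapsto\mathrm{tr}(AEAE)$ is increasing on positive semidefinite matrices. By Young's convolution inequality, Parseval's identity and (17),
$$
\mathrm{tr}(\Sigma_v^{-1}E\Sigma_v^{-1}E)\le\mathrm{tr}\big[\{\mathsf T(1/q)E\}^2\big]\le\frac{\|E\|_F^2}{2\pi}\int_{-\pi}^\pi q^{-2}\lesssim N\|v-v'\|^2_{L^2[0,1]} .
$$
Apply (15) conditionally on the coupled paths of Step 3, and use (16). The laws of the returns under $V^*$ and $V^1$ are within distance $1/8+O(c)$. By Step 2, so are their laws under $V^0$ and $V^1$.

Finally, let $X_0$ be uniform on $[-8,8]$ and independent of everything else. Under each hypothesis, replacing $Y(0)=X_0+U_0$ by $X_0$ changes the joint law of $Y(0)$ and the returns by at most $\mathbb E|U_0|/16\le1/16$. The total distance is therefore at most $1/4+O(c)$, which is below $1/2$ for small $c$. The last assertion is Le Cam's two-point inequality. $\square$

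### 7.5 Proof of Theorem 3

Distinct segments are more than $k\ge L$ observations apart. They are therefore conditionally independent, and $\mathbb E^*=\mathbb E$ in Section 7.3. The argument for (13) gives $\mathbb E(\bar U^4\mid\mathcal G)\lesssim\tau_n^4/k^2\le\Delta^2$. The rest of the proof of Theorem 1 is unchanged.

For the lower bound, take independent $N(0,c_0^2\tau_n^2)$ noise in Step 4 of Section 7.4. Then $q(\omega)\gtrsim n^{-1}+\tau_n^2\omega^2$, so
$$
\int_{-\pi}^\pi q^{-2}\lesssim n^2\min\{1,(\tau_nn^{1/2})^{-1}\}\asymp nN .
$$
This is (17), and the other steps are unchanged. $\square$

### 7.6 Proof of Theorem 4

Fix an admissible $M$ and a level $j$. Let $\Pi_b$ and $Q$ be computed without $S$, and $\Pi_b'$ and $Q^{\rm tr}$ with it. Put $J'=\lfloor J^{1/3}\rfloor\gtrsim N^{1/9}$.

Each product depends only on increments within its block, so a jump alters at most one product. With probability tending to one, the set $\mathcal C$ of altered blocks has at most $J'$ elements. Let $\mathcal D$ be the set of omitted blocks. Then $|\mathcal C\setminus\mathcal D|\le|\mathcal D\setminus\mathcal C|$, and no retained term is larger in modulus than an omitted one. Thus
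$$
\sum_{b\in\mathcal C\setminus\mathcal D}|\Pi_b'|\le\sum_{b\in\mathcal D\setminus\mathcal C}|\Pi_b| .
$$
By Hölder's inequality and Proposition 2,
$$
|Q^{\rm tr}-Q|\le\frac2J\sum_{b\in\mathcal C\cup\mathcal D}|\Pi_b|\le\frac2J(2J')^{3/4}\Big(\sum_b\Pi_b^4\Big)^{1/4}=O_p(\delta^{2H}J^{-1/2}).
$$
So the trimmed statistics satisfy (3), and the argument of Section 7.1 applies to them. $\square$

### 7.7 Proof of Lemma 1

If the real part of $x$ is bounded above, then $|e^x-1|\lesssim\min(1,|x|)$ and $|e^x-1-x|\lesssim|x|^2$. Write $\mathcal T_0$ and $\mathcal T_1$ for the two factors of $\Phi(\psi)$. Since $\int a_0=0$,
$$
\mathcal T_0=\int a_0(e^{\psi_1+\psi_2}-1)+\mathcal R_0(e^{\psi_1},e^{\psi_2}).
$$
Together with (9), this proves (i) for $\mathcal T_0$. The factor $\mathcal T_1$ is handled in the same way.

For (ii), write the first factor of $\Phi(\psi+y)$ as $\mathcal T_0+h_0+\varrho_0$, where
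$$
h_0=\int a_0(e^{y_1+y_2}-1)
$$
is deterministic and
$$
\varrho_0=\int a_0(e^{\psi_1+\psi_2}-1)(e^{y_1+y_2}-1)+\mathcal R_0(e^{\psi_1+y_1},e^{\psi_2+y_2})-\mathcal R_0(e^{\psi_1},e^{\psi_2}).
$$
Define $h_1$ and $\varrho_1$ likewise, and put $\bar y=\min(1,|y|_1)$. Bilinearity and (9) give
$$
\|\varrho_\iota\|_2\lesssim\theta\bar y,\qquad |\mathbb E\mathcal T_\iota|+|\mathbb E\varrho_\iota|\lesssim\theta^2 .
$$
Clearly $|h_\iota|\lesssim\bar y$. Because $a_\iota$ is orthogonal to affine functions, also $|h_\iota|\lesssim|y|_2+|y|_1^2$. The claim now follows from
$$
\mathbb E\Phi(\psi+y)-\mathbb E\Phi(\psi)=h_0h_1+h_0\mathbb E(\mathcal T_1+\varrho_1)+h_1\mathbb E(\mathcal T_0+\varrho_0)+\mathbb E(\mathcal T_0\varrho_1+\varrho_0\mathcal T_1+\varrho_0\varrho_1). \qquad\square
$$

### 7.8 Proof of Lemma 2

The four integrands in the definition of $A(x)$ are smooth in $x$ in every norm $|\!|\!|\cdot|\!|\!|_p$. For $|x|\le1/|\xi|$, their $r$th derivatives have norm $\lesssim|\xi|^r$. By (8) and (9), the $r$th derivatives of $\mathcal T_\iota$ and $\mathcal R_\iota$ have $L^2$ norms $\lesssim|\xi|^r$ and $\lesssim|\xi|^rM^{-1/2}$, respectively. This gives the smoothness of $A$ and the bounds on its derivatives.

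The pair $(-\tilde G,-\tilde W)$ has the law of $(\tilde G,\tilde W)$, and $\mathcal T_\iota$ is even in $\tilde W$. Hence $A$ is even. At $x=0$ the two factors equal $\mathcal R_0(1,1)$ and $\mathcal R_1(1,1)$. These are centred, and independent because they use disjoint cells. Thus $A(0)=0$.

The Lebesgue integrals in (8) vanish at $x=0$. Their first derivatives there are $\mathrm i(\lambda_1+\lambda_2)\int a_0\tilde G$ and $\mathrm i(\lambda_3+\lambda_4)\int a_1\tilde G$. Every other contribution to $A''(0)$ contains $\mathcal R_\iota$ or one of its derivatives. Therefore
$$
A_1=-(\lambda_1+\lambda_2)(\lambda_3+\lambda_4)\,\mathbb E\Big(\int a_0\tilde G\int a_1\tilde G\Big)+O(|\xi|^2M^{-1/2}).
$$
The bounded functions $a_\iota$ and $a$ have the same integral over each interval $[p/(3M),(p+1)/(3M)]$. Hence $\|\int(a_\iota-a)\tilde G\|_2\lesssim M^{-H}$, which gives the formula for $A_1$. $\square$

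### 7.9 Proof of Lemma 3

Note that $m\delta_j\le1$, so $\varepsilon m^H\le1$. For $u\in[0,1]$ put
$$
P_u=\int_{-m}^uK(u-v)\,d\tilde B_v,\qquad I_u=P_u-P_0,\qquad Z_u=\int_{-\infty}^{-m}\{K(u-v)-K(-v)\}\,d\tilde B_v .
$$
Then $\tilde G=I+Z$. The process $Z$ and the variable $G_{t_b}-\varepsilon P_0$ are $\mathcal F_s$-measurable, whereas $P$ and $\tilde W|_{[0,1]}$ are jointly independent of $\mathcal F_s$.

The Gaussian process $Z$ is smooth, $Z_0=0$, and Itô's isometry gives
$$
\|Z_u'\|_2\lesssim m^{H-1},\qquad \|Z_u''\|_2\lesssim m^{H-2}. \tag{18}
$$
Since $\mathrm{Var}(I_u)=u^{2H}-\mathrm{Var}(Z_u)$, polarization gives
$$
\mathrm{Cov}(I_u,P_0)=\tfrac12\{r_m(u)-u^{2H}\},\qquad r_m(u)=\frac{c_H^2}{2H}\{(m+u)^{2H}-m^{2H}\}+\mathrm{Var}(Z_u).
$$
By (18),
$$
r_m(0)=0,\qquad |r_m'|\lesssim m^{2H-1},\qquad |r_m''|\lesssim m^{2H-2}. \tag{19}
$$

Condition on $\mathcal F_s$. For real $x$, tilting the law by $e^{xP_0}/\mathbb Ee^{xP_0}$ shifts $\tilde B$ only on $[-m,0]$. By the Cameron–Martin formula, it leaves $\tilde W|_{[0,1]}$ unchanged and replaces $I_u$ by $I_u+x\,\mathrm{Cov}(I_u,P_0)$. Both sides of the resulting identity for the conditional mean of $e^{xP_0}\Phi(\psi^b)$ are entire in $x$. The identity therefore holds at $x=\mathrm i\Lambda\varepsilon$.

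To state it, put
$$
\psi_q^*(u)=\mathrm i\lambda_q\varepsilon I_u+\tfrac12\lambda_q\Lambda\varepsilon^2u^{2H},\qquad F(y)=\mathbb E\Phi(\psi^*+y)\quad\text{for deterministic }y .
$$
We obtain
$$
\mathbb E\{\Xi_b\Phi(\psi^b)\mid\mathcal F_s\}=\mathbb E(\Xi_b\mid\mathcal F_s)\,F(y^b),\qquad y_q^b=\mathrm i\lambda_q\varepsilon Z-\tfrac12\lambda_q\Lambda\varepsilon^2r_m+\mathrm i\omega_q\delta_ju .
$$
Conditioning on $Z$ in the definition of $A$ gives $A(\varepsilon)=\mathbb EF(y^*)$, where $y_q^*=\mathrm i\lambda_q\varepsilon Z$. Since $|\Xi_b|=1$,
$$
|\mathbb E(D_b\mid\mathcal F_s)|\le|F(y^b)-F(0)|+\mathbb E|F(y^*)-F(0)|. \tag{20}
$$

We apply Lemma 1(ii) to $\psi^*$ with $\theta=|\xi|\varepsilon\le1$. The conditions on $\psi^*$ are immediate. The real part of $y^*$ is zero. By (19), the real part of $y^b$ is bounded by a constant times
$$
|\xi|^2\varepsilon^2m^{2H-1}\le|\xi|^2\max(\delta^{2H},\delta)\le1 .
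$$
Now use (18), (19), $\varepsilon m^H\le1$ and $\delta_j\le\varepsilon m^{H-1}$. For $y=y^b$ and $y=y^*$ they give
$$
\big\||y|_1\big\|_8\lesssim|\xi|^2\varepsilon m^{H-1},\qquad \big\||y|_2+|y|_1^2\big\|_4\lesssim|\xi|^4\varepsilon m^{H-2}.
$$
Hence
$$
\|F(y)-F(0)\|_2\lesssim|\xi|^8(\varepsilon^3m^{H-1}+\varepsilon^2m^{2H-4}).
$$
As $2H-4\le-2$, the lemma follows from (20). $\square$
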